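\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmas}{Theorem AS}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{thmo}{Theorem O}
\newtheorem*{thmp}{Theorem P}
\numberwithin{equation}{section}

\begin{document}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\K{{\mathbb K}}
\def\NN{{\cal N}}
\def\PP{{\cal P}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\dist{\mathop{\rm dist}}
\def\spann{\mathop{\rm span}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}

\title{Orbit closures of typical compact perturbations of the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
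We show that every separable infinite dimensional Banach space carries a compact perturbation $T$ of the identity with two properties. The closed invariant subspaces of $T$ form a chain isomorphic to $[0,1]$, and for every vector $x$ the sequence $T^nx/\log n$ is dense in the invariant subspace generated by $x$. If the space contains uniformly complemented copies of $\ell_p^m$, then no normalization is needed: every non-empty closed invariant set is a subspace, and all vectors outside countably many closed subspaces of infinite codimension are hypercyclic. These properties are typical in the sense of Baire. For the underlying approximation of operators, the critical normalization on general spaces is $\sqrt{\log n}$.
\end{abstract}

\section{Introduction}\label{s1}

Throughout the paper the scalar field $\K$ is $\R$ or $\C$, and $X$ is a separable infinite dimensional Banach space over $\K$. We write $L(X)$ for the algebra of bounded operators on $X$ and $X^*$ for the dual space. The set of polynomials over $\K$ with zero constant term is denoted by $\PP$. If $y\in X$ and $g\in X^*$, then $y\otimes g$ is the operator $x\mapsto g(x)y$.

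\medskip

\noindent{\bf Definition 1.} \ Let $T\in L(X)$ and $x\in X$. By $[x]$ we denote the smallest closed $T$-invariant subspace containing $x$. The vector $x$ is {\it hypercyclic} if its orbit $\{T^nx:n\geq0\}$ is dense in $X$, and {\it supercyclic} if the scalar multiples of the elements of the orbit form a dense set. The operator $T$ is {\it orbit-reflexive} \cite{hnrr} if each $S\in L(X)$ which sends every vector into the closure of its orbit belongs to the strong closure of $\{T^n:n\geq0\}$.

\medskip

\noindent{\bf Definition 2.} \ Let $\NN_0$ be the set of finite rank nilpotent operators on $X$, and let $\NN$ be its closure in the operator norm. A property holds for a {\it typical} $K\in\NN$ if it holds on a dense $G_\delta$ subset of the complete metric space $\NN$.

\medskip

\noindent{\bf Remark.} \ Each $K\in\NN$ is compact. It is also quasinilpotent, since a non-zero eigenvalue of a compact operator survives small perturbations. If $T=e^K$, then $T-I\in\NN$, and $K=\log T$ is the sum of a power series in $T-I$. Hence $T$ and $K$ have the same closed invariant subspaces. The map $K\mapsto e^K-I$ is a homeomorphism of $\NN$ onto itself, so it makes no difference whether one studies $e^K$ or $I+K$ for a typical $K$.

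\medskip

\noindent{\bf Definition 3.} \ We say that $X$ {\it contains uniformly complemented} $\ell_p^m$ if there are $p\in[1,\infty]$ and $c\geq1$ such that for each $m\in\N$ one can find operators $U:\ell_p^m\to X$ and $V:X\to\ell_p^m$ with $VU=I$, $\|U\|\leq1$ and $\|V\|\leq c$.

\medskip

A series of theorems describes the dynamics available on an arbitrary $X$. Herzog \cite{her} found a supercyclic operator, Ansari \cite{ans} and Bernal-Gonz\'alez \cite{ber} a hypercyclic one, Grivaux \cite{gri} a mixing one, and Shkarin \cite{shk} an operator satisfying the Kitai Criterion. Shkarin \cite{shk2} also proved that $I+K$ is hypercyclic for a typical $K\in\NN$. These results concern the orbits of a dense or a residual set of vectors.

Much more is known on particular spaces. Read \cite{read} constructed an operator on $\ell_1$ for which every non-zero vector is hypercyclic. Answering a question of Preiss, Grivaux and Roginskaya \cite{gr1} constructed a Hilbert space operator whose orbit closures form a chain of linear subspaces, so that its non-hypercyclic vectors form a Gauss null set. Their method needs a complemented copy of $\ell_p$ or $c_0$, see \cite{gr2}. For recent constructions of Hilbert space operators without invariant subspaces we refer to the references in \cite{conv}. On the other hand, each operator on the Argyros--Haydon space \cite{ah} is a scalar plus a compact operator, and therefore has non-trivial closed invariant subspaces.

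We ask how much of Read's phenomenon is present on an arbitrary space. By the last example, one has to work with compact perturbations of scalars, and invariant subspaces cannot be avoided. It turns out that the subspaces can be made to form a single chain, and that after a slight rescaling they are the only obstruction to density.

\begin{theorem}\label{all}
Let $X$ be a separable infinite dimensional Banach space, and let $\{a_n\}$ be positive numbers such that
\begin{equation}\label{an}
\lim_{n\to\infty}\frac{a_n}{n}=0\quad\text{and}\quad
\limsup_{n\to\infty}\frac{a_n}{\sqrt{\log n}}=\infty.
\end{equation}
Then for a typical $K\in\NN$ the operator $T=e^K$ has the following properties.
\begin{itemize}
\item[\rm(A1)] The closed invariant subspaces of $T$ form a chain $\{M_s\}_{0\leq s\leq1}$, order isomorphic to $[0,1]$.
\item[\rm(A2)] For each $q\in\PP$, a subsequence of $\{a_n^{-1}T^n\}$ converges to $q(K)$ in the operator norm.
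\item[\rm(A3)] For every $x\in X$, the set $\{a_n^{-1}T^nx:n\in\N\}$ is dense in $[x]$.
\item[\rm(A4)] A non-empty closed $T$-invariant set which is convex, or is stable under multiplication by positive numbers, is one of the subspaces $M_s$.
\end{itemize}
\end{theorem}

By (A1), we have $[x]=X$ unless $x$ belongs to one of the closed subspaces $M_{1-1/k}$, $k\in\N$, and these have infinite codimension. Their union is $\sigma$-porous and has measure zero for each non-degenerate Gaussian measure. Every vector outside this union is supercyclic for $T$.

Under a weak local assumption on $X$, the factors $a_n$ can be dropped.

\begin{theorem}\label{loc}
Let $X$ be a separable Banach space containing uniformly complemented $\ell_p^m$. Then for a typical $K\in\NN$ the operator $T=e^K$ satisfies {\rm(A1)} and has the following properties.
\begin{itemize}
\item[\rm(B1)] For each $q\in\PP$, a subsequence of $\{T^n\}$ converges strongly to $I+q(K)$.
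\item[\rm(B2)] The non-empty closed $T$-invariant subsets of $X$ are exactly the subspaces $M_s$. In particular, the orbit of every $x$ is dense in $[x]$, and every vector outside $\bigcup_kM_{1-1/k}$ is hypercyclic.
\item[\rm(B3)] $T$ is not orbit-reflexive.
\end{itemize}
\end{theorem}

The assumption holds if $X$ is $K$-convex \cite{ft}, that is, has non-trivial type \cite{pis1}. It also holds if $X$ or $X^*$ has no finite cotype \cite{mp}, and if $X$ has an unconditional basis \cite{tza}. Thus it covers all superreflexive spaces and the Argyros--Haydon space. A recent preprint \cite{oai} on the cotype--cotype conjecture gives the following consequence. That preprint is used nowhere else in the paper.

\begin{corollary}\label{ap}
The conclusion of Theorem~{\rm\ref{loc}} holds for each separable infinite dimensional Banach space with the approximation property.
\end{corollary}

Some geometric assumption in Theorem~\ref{loc} is necessary, and the order $\sqrt{\log n}$ in (\ref{an}) is exact. Indeed, we shall see that on a space constructed by Pisier, $\|e^{nK}\|/\sqrt{\log n}\to\infty$ for every non-zero $K\in\NN$.

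The proofs share one scheme. A nilpotent operator is first moved to a nearby operator $A$ with eigenvalues close to $2\pi ik/n$, for which $e^{nA}$ can be prescribed exactly. Nilpotency is then restored by coupling $A$ very weakly to an auxiliary matrix placed elsewhere in $X$. The main task is to keep the exponential of this matrix small.

Several ingredients have predecessors. The idea of letting powers of an operator imitate polynomials, with a uniform bound on the remainder, is due to Read; it is the (c)-part of \cite{gr1}. The Baire space $\NN$ comes from \cite{shk2}, and Dvoretzky's theorem plays a similar role in \cite{shk}. An abstract Banach algebra in which the multiples of the powers of one element are dense was constructed by Shkarin \cite{shk3}; compare (A2). Lemma~\ref{long} is related to the approximation of normal operators by nilpotent ones \cite{herr} and uses slowly varying vectors as in Berg's technique \cite{berg}.

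Section~\ref{s2} contains the proofs of the results stated above. In Section~\ref{s3} we prove their sharpness and compare them with the Kitai Criterion.

\section{Typical operators in $\NN$}\label{s2}

We fix a dense sequence $\{u_j\}$ in $X$ and a countable set $\PP_0\subset\PP$, consisting of all polynomials with coefficients in a countable dense subfield of $\K$. For $K\in\NN$ and $x\in X$, let $H_K(x)$ be the closure of $\{q(K)x:q\in\PP\}$. It is a closed $K$-invariant subspace. In the real case, eigenvalues and resolvents refer to the complexification.

\subsection{Jordan blocks}\label{s2-1}

A pair $(N,Q)$ will be called a {\it block} if $Q$ is a projection on $X$ of finite even rank $d>0$, $N=QNQ$, and the restriction of $N$ to $E=QX$ is nilpotent of order exactly $d$. The spaces $E_j=E\cap\ker N^j$, $0\leq j\leq d$, are then the only $N$-invariant subspaces of $E$. Moreover, $q(N)x=q(N)Qx$ for $q\in\PP$, and
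\begin{equation}\label{flag}
\{q(N)x:q\in\PP\}=E_{j-1}\quad\text{if}\quad Qx\in E_j\setminus E_{j-1}.
\end{equation}

\begin{lemma}\label{block}
Let $N\in\NN_0$, let $M$ be a finite dimensional $N$-invariant subspace, $F\subset X$ a finite set, $g\in X^*$ and $\epsilon>0$. Then there is a block $(N',Q)$ such that $\|N'-N\|<\epsilon$, $F\cup M\subset QX$, $N'M\subseteq M$ and $gQ=g$.
\end{lemma}

\begin{proof}
Let $G$ be the span of $F\cup M\cup NX$. Choose a closed subspace $Y\subseteq\ker N\cap\ker g$ of finite positive even codimension with $Y\cap G=\{0\}$, and a complement $E\supseteq G$ of $Y$. Let $Q$ be the projection onto $E$ along $Y$. Then $N=QNQ$ and $gQ=g$. Take a basis of $E$ which begins with a basis of $M$ and in which $N|_E$ is strictly upper triangular. We obtain $N'$ by an arbitrarily small change of this matrix which makes all entries immediately above the diagonal non-zero.
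\end{proof}

\subsection{The lattice of invariant subspaces}\label{s2-2}

\begin{proposition}\label{lattice}
For a typical $K\in\NN$, the operator $T=e^K$ satisfies {\rm(A1)}, and $H_K(x)=[x]$ for every $x\in X$.
\end{proposition}

We use the Aronszajn--Smith theorem \cite{as} in the following form. Hilden's proof \cite{hil} of it works over both fields.

\begin{thmas}
A compact quasinilpotent operator on an infinite dimensional Banach space has a non-trivial closed invariant subspace.
\end{thmas}

\begin{lemma}\label{distance}
Let $N\in\NN_0$, $u\in X$ and $0<r<\|u\|$. Then there is a finite dimensional $N$-invariant subspace $M$ with $\dist(u,M)=r$.
\end{lemma}

\begin{proof}
Put $L_k=\spann\{N^ju:j\geq k\}$. Since $u\in L_0$ and $L_k=\{0\}$ for large $k$, there is a largest $k$ with $\dist(u,L_k)\leq r$. Let $L=L_{k+1}$ and $v=N^ku$. Then $L_k=L+\K v$ and $v\notin L$. Take $g\in X^*$ of norm one which vanishes on $L$ and satisfies $g(u)=\dist(u,L)>r$. The space $\ker N\cap\ker g$ is infinite dimensional, so it contains a vector $w\notin L_k$. The subspaces
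$$
M(s)=L+\K((1-s)v+sw),\quad 0\leq s\leq1,
$$
are $N$-invariant and have the same dimension. Hence $\dist(u,M(s))$ is continuous in $s$. It is at most $r$ for $s=0$, and it exceeds $r$ for $s=1$ because $g$ vanishes on $M(1)$. Thus it takes the value $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lattice}]
For $k\in\N$, let ${\cal U}_k$ be the set of $K\in\NN$ for which there is a finite set $\Pi\subset\PP$ with
$$
\sup_{\|x\|,\|y\|\leq1}\ \min_{q\in\Pi}\ \min\{\|q(K)x-Ky\|,\|q(K)y-Kx\|\}<\frac1k.
$$
This set is open. Let $(N,Q)$ be a block and take $K=N$. By (\ref{flag}), for any $x$ and $y$ one of the two norms above vanishes for a suitable $q\in\PP$. These norms are continuous functions of $(Qx,Qy)$, which ranges over a bounded subset of a finite dimensional space. By compactness, $N\in{\cal U}_k$. Hence ${\cal U}_k$ is dense by Lemma~\ref{block}.

If $K$ belongs to all ${\cal U}_k$, then for any $x,y\in X$ either $Ky\in H_K(x)$ or $Kx\in H_K(y)$. Therefore
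\begin{equation}\label{compare}
H_K(y)\subseteq H_K(x)\quad\text{or}\quad H_K(x)\subseteq H_K(y).
\end{equation}

Next, for $u\in X$ and $0<2\delta<\|u\|$, let ${\cal V}(u,\delta)$ be the set of $K\in\NN$ for which there is a finite set $\Pi\subset\PP$ with
$$
\sup_{\|x-u\|\leq\delta}\ \min_{q\in\Pi}\|q(K)x-u\|<3\delta.
$$
This set is open as well. To see that it is dense, let $N\in\NN_0$. By Lemma~\ref{distance} there is a finite dimensional $N$-invariant subspace $M$ with $\dist(u,M)=2\delta$. Take $g\in X^*$ of norm one which vanishes on $M$ and satisfies $g(u)=2\delta$. Lemma~\ref{block} gives a block $(N',Q)$ with $N'$ arbitrarily close to $N$, such that $gQ=g$ and $M$ is one of the corresponding spaces $E_j$.

If $\|x-u\|\leq\delta$, then $|g(Qx)|=|g(x)|\geq\delta$. Thus these vectors $Qx$ lie in a compact subset of $QX\setminus M$. For each $y$ in that compact set, (\ref{flag}) shows that $\{q(N')y:q\in\PP\}$ contains $M$. So $\|q(N')y-u\|=2\delta$ for some $q\in\PP$. By compactness, $N'\in{\cal V}(u,\delta)$.

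A typical $K$ belongs to all ${\cal U}_k$ and to all ${\cal V}(u_j,\delta)$ with rational $\delta\in(0,\|u_j\|/2)$. Fix such a $K$. If $x\neq0$ and $\delta$ is a small positive rational number, choose $j$ with $\|x-u_j\|\leq\delta$. We get $\dist(x,H_K(x))<4\delta$. Hence $x\in H_K(x)$ for all $x$, that is, $H_K(x)=[x]$.

It remains to prove (A1). Let $M$ and $M'$ be closed invariant subspaces and suppose that $x\in M\setminus M'$. For $y\in M'$, the inclusion $[x]\subseteq[y]$ is impossible, so $y\in[x]\subseteq M$ by (\ref{compare}). Thus $M'\subseteq M$, and the closed invariant subspaces form a chain. This chain is a complete lattice.

The chain has no gaps. Indeed, let $M'\subsetneq M$. The operator induced by $K$ on $M/M'$ is compact and quasinilpotent. It has dense range, since $x\in H_K(x)$ for $x\in M$. Hence $M/M'$ is infinite dimensional, and Theorem~AS provides a closed invariant subspace strictly between $M'$ and $M$.

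Finally, the function
$$
M\mapsto\sum_{j=1}^\infty\frac{\dist(u_j,M)}{2^j(1+\|u_j\|)}
$$
is strictly decreasing on the chain. Pick one subspace for each rational interval which meets the range of this function. Since there are no gaps, the chosen subspaces form a countable order dense subset. By Cantor's characterization of the real interval, the chain is order isomorphic to $[0,1]$.
\end{proof}

\subsection{Prescribing the exponential}\label{s2-3}

The next proposition is the main step in the proofs of both theorems.

\begin{proposition}\label{main}
Let $(N,Q)$ be a block, $q\in\PP$, and let $a_n>0$ satisfy $a_n=o(n)$. Then for all large $n$ there are $K_n\in\NN_0$ and $A_n,Z_n\in L(X)$ such that $Z_nQ=0$ and, in the operator norm,
\begin{equation}\label{maineq}
K_n\to N,\qquad A_n\to N,\qquad e^{nK_n}-I-a_nq(A_n)-Z_n\to0.
\end{equation}
Moreover,
\begin{itemize}
\item[\rm(i)] one can achieve $\|Z_n\|=O(\sqrt{\log n})$;
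\item[\rm(ii)] if $X$ contains uniformly complemented $\ell_p^m$, one can achieve $\|Z_n\|\leq C$, where $C$ depends only on $X$.
\end{itemize}
\end{proposition}

We first construct $A_n$. Let $E=QX$ and $d=\dim E$. Choose $e\in E$ such that $e,Ne,\dots,N^{d-1}e$ is a basis of $E$. Let $\phi\in X^*$ be the last coordinate functional of this basis, extended so that $\phi Q=\phi$. Put $r=\pi d+1$.

\begin{lemma}\label{exact}
For all large $n$ there are operators $A_n=QA_nQ$ such that $\|A_n-N\|=O(1/n)$, $A_n^je=N^je$ for $0\leq j<d$, and
\begin{equation}\label{exp}
e^{nA_n}=I+a_nq(A_n).
\end{equation}
The eigenvalues $\mu$ of $nA_n|_E$ are simple and satisfy $|\Re\mu|\leq1$, $|\Im\mu|\geq3$ and $|\mu|\leq r$.
\end{lemma}

\begin{proof}
Since $q(0)=0$ and $a_n=o(n)$, the entire functions $e^z-1-a_nq(z/n)$ converge to $e^z-1$ locally uniformly. By the Hurwitz theorem, for large $n$ the $n$-th function has exactly one zero $\mu_{n,k}$ in each of the disks $|z-2\pi ik|<1$, where $k=\pm1,\dots,\pm d/2$. If $\K=\R$, then $\mu_{n,-k}=\overline{\mu_{n,k}}$. Hence
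$$
\prod_k\Bigl(z-\frac{\mu_{n,k}}n\Bigr)=z^d-\sum_{j=0}^{d-1}\gamma_{n,j}z^j
$$
with $\gamma_{n,j}\in\K$ and $\gamma_{n,j}=O(1/n)$. Define
$$
A_n=N+\Bigl(\sum_{j=0}^{d-1}\gamma_{n,j}N^je\Bigr)\otimes\phi.
$$
On $E$ this is the companion operator of the above polynomial, so it has the simple eigenvalues $\mu_{n,k}/n$. On $\ker Q$ it is zero. Each of these eigenvalues, and also $0$, solves the equation $e^{n\lambda}=1+a_nq(\lambda)$. This gives (\ref{exp}).
\end{proof}

We shall repeatedly use the identity
\begin{equation}\label{sum}
e^{D+B}=e^D+e^B-I\quad\text{if}\quad DB=BD=0.
\end{equation}

\subsection{Restoring nilpotency on an arbitrary space}\label{s2-4}

Here we couple $nA_n$ to a bounded matrix of size $m$ in such a way that the coupling is exponentially small in $m$. This allows $m$ to be of order $\log n$. The matrix is placed in $X$ by means of Dvoretzky's theorem \cite{dvo}.

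\begin{thmd}
For each infinite dimensional Banach space $Y$ and each $m\in\N$, there is an operator $U:\ell_2^m\to Y$ with $\|y\|/2\leq\|Uy\|\leq\|y\|$ for all $y\in\ell_2^m$.
\end{thmd}

\begin{proof}[Proof of Proposition~\ref{main}\,{\rm(i)}]
In this proof, the constants in the $O$-symbols do not depend on $n$. Put
$$
D=nA_n,\qquad m=\lceil4d\log_2n\rceil,\qquad\rho=8r,\qquad\sigma=2^{-m}.
$$
Let $b_0,\dots,b_{m-1}$ be the canonical basis of $\ell_2^m$ and $b_j^*$ the coordinate functionals. Take $U$ from Theorem~D with $Y=\ker Q$. The functionals $b_j^*U^{-1}$ on the range of $U$ have norm at most $2$. Extending them by the Hahn--Banach theorem and composing with $I-Q$, we obtain $V:X\to\ell_2^m$ with
\begin{equation}\label{UV}
VU=I,\quad QU=0,\quad VQ=0,\quad\|U\|\leq1,\quad\|V\|\leq2\|I-Q\|\sqrt m.
\end{equation}

Let $\chi$ be the monic characteristic polynomial of $D|_E$. Its roots lie in the disk $|z|\leq r$. For $|z|=2r$ we have $|\chi(z)|\geq r^d$ and $\|z-D\|=O(n)$. By Cramer's rule, $\|(z-D|_E)^{-1}\|=O(n^{d-1})$ on this circle. The Cauchy formula now gives
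\begin{equation}\label{powers}
\|D^{d+m}e\|=O(n^{d-1}(2r)^m),\qquad\sup_{0\leq s\leq1}\|e^{sD}\|=O(n^{d-1}).
\end{equation}
Expand $z^d/\chi(z)=\sum_{k\geq0}c_kz^{-k}$ for $|z|>r$. Then $c_0=1$. Since $|z^d/\chi(z)|\leq2^d$ for $|z|=2r$, we have $|c_k|\leq2^d(2r)^k$. Division with remainder yields
\begin{equation}\label{divide}
z^{d+m}=\chi(z)\sum_{k=0}^mc_kz^{m-k}+h(z),\qquad\deg h<d,
\end{equation}
and $h(D)e=D^{d+m}e$ by the Cayley--Hamilton theorem.

Define an operator $B$ on $\ell_2^m$ by
$$
Bb_j=\rho b_{j+1}\ \ (0\leq j<m-1),\qquad Bb_{m-1}=-\sum_{k=1}^mc_k\rho^{1-k}b_{m-k}.
$$
The bound on $c_k$ gives $\|B\|\leq(1+2^d)\rho$. Put
$$
\Delta=\sigma n^{1-d}\,Ub_0\otimes\phi-\sigma^{-1}\rho^{1-m}\,D^{d+m}e\otimes(b_{m-1}^*V),\qquad S=D+UBV+\Delta.
$$

We claim that $S$ is nilpotent. The operator $Q+UV$ is a projection onto $E\oplus U(\ell_2^m)$, and $S=(Q+UV)S(Q+UV)$. Identify the algebra $\K[z]/(z^{d+m})$ with $E\oplus U(\ell_2^m)$ by the linear bijection
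$$
z^j\mapsto D^je=n^jN^je\ \ (0\leq j<d),\qquad\chi(z)z^j\mapsto\sigma\rho^jUb_j\ \ (0\leq j<m).
$$
Then $S$ corresponds to multiplication by $z$. Only two basis elements need to be checked. First, $z\cdot z^{d-1}=(z^d-\chi)+\chi$ corresponds to $D^de+\sigma Ub_0=SD^{d-1}e$. Second, by (\ref{divide}),
$$
z\cdot\chi z^{m-1}=-h-\chi\sum_{k=1}^mc_kz^{m-k}
$$
in the quotient algebra. This corresponds to
$$
-D^{d+m}e-\sigma\sum_{k=1}^mc_k\rho^{m-k}Ub_{m-k}=S(\sigma\rho^{m-1}Ub_{m-1}).
$$
Hence $S\in\NN_0$.

By (\ref{UV}), (\ref{powers}) and the choice of $m$,
$$
\|\Delta\|=O(n^{d-1}\sqrt m\,2^{-m})=O(n^{-3d}).
$$
Let $W=D+UBV$. By (\ref{sum}), $e^{sW}=e^{sD}+U(e^{sB}-I)V$, and so $\Gamma=\sup_{0\leq s\leq1}\|e^{sW}\|=O(n^d)$. Iterating Duhamel's formula, we get
$$
\|e^{W+\Delta}-e^W\|\leq\sum_{k=1}^\infty\frac{\Gamma^{k+1}\|\Delta\|^k}{k!}=O(n^{-d}).
$$

Set $K_n=S/n$ and $Z_n=U(e^B-I)V$. Then $Z_nQ=0$, $\|Z_n\|=O(\sqrt{\log n})$ and $\|K_n-A_n\|=O(\sqrt{\log n}/n)$. By (\ref{exp}), $e^W=I+a_nq(A_n)+Z_n$, and (\ref{maineq}) follows.
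\end{proof}

\subsection{Restoring nilpotency with a uniform bound}\label{s2-5}

For part (ii), the size of the auxiliary matrix does not matter. However, the bound on its exponential must not depend on $Q$ or on $r$, and this calls for a different construction.

\begin{lemma}\label{position}
Let $X$ contain uniformly complemented $\ell_p^m$ with constant $c$. For each finite rank projection $Q$ and each $m\in\N$, there are $U:\ell_p^m\to X$ and $V:X\to\ell_p^m$ such that $VU=I$, $QU=0$, $VQ=0$, $\|U\|\leq3$ and $\|V\|\leq2c$.
\end{lemma}

\begin{proof}
Take $U_0:\ell_p^l\to X$ and $V_0:X\to\ell_p^l$ as in Definition~3, and let $\{b_j\}$ be the canonical basis. The pairs $(QU_0b_j,b_j^*V_0Q)$ lie in a bounded subset of the finite dimensional space $QX\times Q^*X^*$, and this subset does not depend on $l$. Given $\delta>0$, we can therefore choose $l$ so large that there are $2m$ distinct indices $j_1,\dots,j_{2m}$ for which these pairs are mutually $\delta$-close. Define $U_1:\ell_p^m\to X$ and $V_1:X\to\ell_p^m$ by
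$$
U_1b_k=U_0(b_{j_{2k}}-b_{j_{2k-1}}),\qquad b_k^*V_1=\tfrac12(b_{j_{2k}}^*-b_{j_{2k-1}}^*)V_0.
$$
Then $V_1U_1=I$, $\|U_1\|\leq2$ and $\|V_1\|\leq c$, while $\|QU_1\|$ and $\|V_1Q\|$ are at most $m\delta$. For small $\delta$, the operators $U=(I-Q)U_1$ and $V=(I-V_1QU_1)^{-1}V_1(I-Q)$ have the required properties.
\end{proof}

For a function $f(z)=\sum_{k\geq0}f_kz^k$ analytic in the unit disk, we write $\|f\|_+=\sum_k|f_k|$.

\begin{lemma}\label{conformal}
Let $\mu\in\C$, $|\Re\mu|\leq1$ and $|\Im\mu|\geq3$. Then there is $f$ such that $f(0)=0$, $f(1)=\mu$, $\|f\|_+\leq6|\mu|$ and $\|e^f\|_+\leq32$.
\end{lemma}

\begin{proof}
Conjugating the coefficients if necessary, we may assume that $\tau=\Im\mu\geq3$. Consider the polygonal Jordan domain
$$
\Omega=\bigl((-\tau-1,2)\times(-1,\tau+1)\bigr)\setminus\bigl([-\tau,2)\times[1,\tau-1]\bigr)
$$
in $\C=\R^2$. It contains $0$ and $\mu$, and its boundary has length $6\tau+14\leq12\tau$. The boundary consists of four horizontal sides lying in $\Re\zeta\leq2$, two vertical sides of length $2$ on the line $\Re\zeta=2$, and two vertical sides of total length $2\tau$ lying in $\Re\zeta\leq-\tau$. Hence
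$$
\int_{\partial\Omega}|e^\zeta|\,|d\zeta|\leq4e^2+4e^2+2\tau e^{-\tau}<60.
$$

Let $g$ be a conformal map of the unit disk onto $\Omega$ with $g(0)=0$. After a rotation, $g(s)=\mu$ for some $s\in(0,1)$. Since $\partial\Omega$ is rectifiable, $g'\in H^1$ and $g$ is absolutely continuous on the circle. Hardy's inequality states that
$$
\|F\|_+\leq|F(0)|+\frac12\int_0^{2\pi}|F'(e^{i\theta})|\,d\theta\quad\text{if}\quad F'\in H^1;
$$
see \cite[Chapter~3]{dur} for these facts. Applying it to $g$ and to $e^g$, we get $\|g\|_+\leq6\tau$ and $\|e^g\|_+\leq31$. It remains to put $f(z)=g(sz)$.
\end{proof}

\begin{lemma}\label{long}
Let $X$ contain uniformly complemented $\ell_p^m$. Then there is a constant $C$ with the following property. Suppose that $Q$ is a finite rank projection, $D=QDQ$, and the eigenvalues $\mu$ of $D|_{QX}$ are simple and satisfy $|\Re\mu|\leq1$, $|\Im\mu|\geq3$ and $|\mu|\leq r$. Then for each $\eta>0$ there are $S\in\NN_0$ and $B\in L(X)$ such that
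$$
QB=BQ=0,\quad\|B\|\leq Cr,\quad\|e^B-I\|\leq C,\quad\|S-D-B\|<\eta.
$$
\end{lemma}

\begin{proof}
Identify $E=QX$ with $\C^k$ by a $\K$-linear bijection under which $D|_E$ becomes diagonal, with entries $\mu_1,\dots,\mu_k$. If $\K=\R$, we take one eigenvalue from each conjugate pair. Let $f_j$ be the function given by Lemma~\ref{conformal} for $\mu_j$. These data are now fixed, and we shall let $m\to\infty$.

Let $J$ be the nilpotent forward shift on the complex space $\ell_p^m$, and put $h_l=\sin(\pi l/(m+1))$. Define a vector $v$ and a functional $w$ by
$$
v=m^{-1/p}(h_1,\dots,h_m),\qquad w(y)=\frac{2m^{1/p}}{m+1}\sum_{l=1}^mh_ly_l.
$$
Then $w(v)=1$, $\|v\|\leq1$ and $\|w\|\leq2$. Since $h_0=h_{m+1}=0$ and $|h_{l+1}-h_l|\leq\pi/(m+1)$, both $\|Jv-v\|$ and $\|wJ-w\|$ tend to $0$. As $\|J\|\leq1$ and the Taylor coefficients of $f_j$ are summable, dominated convergence gives
\begin{equation}\label{folner}
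\|f_j(J)v-\mu_jv\|\to0,\qquad\|wf_j(J)-\mu_jw\|\to0.
\end{equation}

Let $Y$ be the $\ell_p$-sum of $k$ copies of the complex space $\ell_p^m$, regarded as a space over $\K$, and let $R=f_1(J)\oplus\dots\oplus f_k(J)$. Since $f_j(0)=0$, the operator $R$ is nilpotent. Moreover, $\|R\|\leq6r$ and $\|e^R\|\leq32$. Define $\iota:E\to Y$ and $\kappa:Y\to E$ by
$$
\iota(s_1,\dots,s_k)=(s_1v,\dots,s_kv),\qquad\kappa(y_1,\dots,y_k)=(w(y_1),\dots,w(y_k)).
$$
Their norms are bounded as $m\to\infty$, and $\kappa\iota=I$. The projection $P=\iota\kappa$ is a direct sum of copies of $v\otimes w$, so $\|P\|\leq2$ regardless of the norm of $E$.

Put $B_0=(I-P)R(I-P)$ and $R_0=\iota D\kappa+B_0$. By (\ref{folner}),
$$
R-R_0=(R\iota-\iota D)\kappa+\iota(\kappa R-D\kappa)(I-P)\to0
$$
in norm. Since $\|R\|\leq6r$, it follows that $\|e^{R_0}\|\leq33$ for large $m$. The operator $R_0$ commutes with $P$, and $B_0=(I-P)R_0$. Hence $e^{B_0}-I=(I-P)(e^{R_0}-I)$, and for large $m$
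\begin{equation}\label{B0}
\|B_0\|\leq54r,\qquad\|e^{B_0}-I\|\leq102.
\end{equation}

If $\K=\C$, then $Y=\ell_p^{km}$. If $\K=\R$, then $Y$ is $2$-isomorphic to the real space $\ell_p^{2km}$. So Lemma~\ref{position} gives $U:Y\to X$ and $V:X\to Y$ with $VU=I$, $QU=0$ and $VQ=0$, whose norms are bounded by a constant depending only on $X$. Define
$$
\alpha=\kappa+U(I-P):Y\to X,\qquad\beta=\iota Q+(I-P)V:X\to Y.
$$
Then $\beta\alpha=P+(I-P)=I$, and so $S=\alpha R\beta$ belongs to $\NN_0$. Furthermore, $\alpha\iota$ is the inclusion of $E$ in $X$, and
$$
\kappa\beta=Q,\qquad\alpha B_0=UB_0,\qquad B_0\beta=B_0V.
$$
Therefore $\alpha R_0\beta=D+B$, where $B=UB_0V$.

The norms of $\alpha$ and $\beta$ are bounded as $m\to\infty$. Hence $S-D-B=\alpha(R-R_0)\beta$ has norm less than $\eta$ for large $m$. Finally, $QB=BQ=0$ and $e^B-I=U(e^{B_0}-I)V$, so the bounds for $B$ follow from (\ref{B0}).
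\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}\,{\rm(ii)}]
Apply Lemma~\ref{long} to $D=nA_n$. The bound $\|D+B\|\leq\|D\|+Cr$ does not depend on $\eta$. So we can choose $\eta\leq1$ so small that $\|e^S-e^{D+B}\|<1/n$. Put $K_n=S/n$ and $Z_n=e^B-I$. Then $Z_nQ=0$, $\|Z_n\|\leq C$ and $\|K_n-A_n\|\leq(Cr+1)/n$. By (\ref{sum}) and (\ref{exp}), $e^{D+B}=I+a_nq(A_n)+Z_n$, which gives (\ref{maineq}).
\end{proof}

\subsection{Proof of Theorem~\ref{all}}\label{s2-6}

For $q\in\PP_0$ and $k\in\N$, let ${\cal O}(q,k)$ be the set of $K\in\NN$ such that
$$
\|a_n^{-1}e^{nK}-q(K)\|<1/k\quad\text{for some $n\geq k$ with $a_n\geq k$}.
$$
This set is open. Let $(N,Q)$ be a block and take $K_n$, $A_n$, $Z_n$ from Proposition~\ref{main}\,(i). Then
$$
\|a_n^{-1}e^{nK_n}-q(K_n)\|\leq\|q(A_n)-q(K_n)\|+O\bigl(a_n^{-1}\sqrt{\log n}\bigr).
$$
By (\ref{an}), the right-hand side tends to $0$ along a subsequence on which $a_n\to\infty$. Thus $N$ lies in the closure of ${\cal O}(q,k)$. By Lemma~\ref{block}, ${\cal O}(q,k)$ is dense.

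A typical $K$ belongs to all these sets and satisfies the conclusion of Proposition~\ref{lattice}. Fix such a $K$. Then (A1) holds. Each $q(K)$ with $q\in\PP$ is a norm limit of operators $q_j(K)$ with $q_j\in\PP_0$. Hence (A2) holds, and the subsequence can be chosen so that $a_n\to\infty$ along it. For each $x\in X$, the vectors $a_n^{-1}T^nx$ lie in $[x]=H_K(x)$, so (A3) follows from (A2).

To prove (A4), let $F$ be a non-empty closed invariant set and $x\in F$. If $F$ is stable under multiplication by positive numbers, then $[x]\subseteq F$ by (A3). If $F$ is convex, it contains $(1-a_n^{-1})x+a_n^{-1}T^nx$ whenever $a_n\geq1$. Along a suitable subsequence these vectors converge to $x+q(K)x$. So $F$ contains $x+H_K(x)=[x]$. In both cases $F$ is the union of the chain $\{[x]:x\in F\}$. Therefore $F$ is a closed invariant linear subspace. \qed

\subsection{Proof of Theorem~\ref{loc} and Corollary~\ref{ap}}\label{s2-7}

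Let $C$ be the constant from Proposition~\ref{main}\,(ii). For $q\in\PP_0$ and $k\in\N$, let ${\cal W}(q,k)$ be the open set of those $K\in\NN$ for which there is $n\geq k$ such that
$$
\|e^{nK}-I-q(K)\|<C+1,\qquad\max_{j\leq k}\|(e^{nK}-I-q(K))u_j\|<1/k.
$$
Let $(N,Q)$ be a block with $u_1,\dots,u_k\in QX$. We apply Proposition~\ref{main}\,(ii) with $a_n=1$. Since $q(A_n)-q(K_n)\to0$ and $Z_nu_j=0$ for $j\leq k$, we have $K_n\in{\cal W}(q,k)$ for large $n$. By Lemma~\ref{block}, ${\cal W}(q,k)$ is dense.

Fix $K$ which belongs to all these sets and satisfies the conclusion of Proposition~\ref{lattice}. Given $q\in\PP$, choose $q_k\in\PP_0$ with $q_k(K)\to q(K)$, and let $n_k\geq k$ witness that $K\in{\cal W}(q_k,k)$. The operators $T^{n_k}-I-q(K)$ are uniformly bounded and tend to zero on each $u_j$. Hence they tend to zero strongly, which proves (B1).

By (B1), the closure of the orbit of any $x$ contains $x+H_K(x)=[x]$, and so equals $[x]$. A non-empty closed invariant set is therefore the union of a chain of subspaces, and is itself a subspace. This proves (B2).

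For (B3), choose a non-zero $y\in M_{1/2}$ and a non-zero $g\in X^*$ vanishing on $M_{1/2}$. If $g(x)\neq0$, then $x\notin M_{1/2}$, and $y\in M_{1/2}\subseteq[x]$ by (A1). Thus $y\otimes g$ sends every vector into the closure of its orbit. Suppose that $y\otimes g$ belongs to the strong closure of the powers of $T$. Then it commutes with $T$, so $\K y$ is a one-dimensional invariant subspace. This contradicts (A1), and Theorem~\ref{loc} is proved.

Corollary~\ref{ap} rests on the following result of \cite{oai}.

\begin{thmo}
A non-zero real Banach space with the approximation property is $K$-convex if and only if both the space and its dual have finite cotype.
\end{thmo}

Let $X$ have the approximation property. If $X$ or $X^*$ has no finite cotype, then $X$ contains uniformly complemented copies of $\ell_\infty^m$ or $\ell_1^m$, respectively \cite{mp}. Otherwise, Theorem~O, applied to the underlying real space, shows that $X$ is $K$-convex. Then $X$ contains uniformly complemented copies of $\ell_2^m$ \cite{ft}. In each case Theorem~\ref{loc} applies. \qed

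\section{Concluding remarks}\label{s3}

Proposition~\ref{main} holds for all large $n$. Hence, in Theorem~\ref{loc}, the exponents may be restricted to any infinite set $\Lambda\subseteq\N$ fixed in advance. For a typical $K$, the set $\{T^nx:n\in\Lambda\}$ is then dense in $[x]$ for every $x$.

The operator $K$ in Theorem~\ref{all} can be chosen nuclear. The perturbations in Lemma~\ref{block} take place in a fixed finite dimensional space of operators. In the proof of Proposition~\ref{main}\,(i), the operator $K_n-N$ has rank $O(\log n)$ and norm $O(\sqrt{\log n}/n)$, so its nuclear norm tends to zero. Thus the same proof works in the closure of $\NN_0$ in the nuclear norm.

We now show that the order $\sqrt{\log n}$ cannot be improved. We use a theorem of Pisier \cite{pis2}, see also \cite[Chapter~10]{pis3}.

\begin{thmp}
There is a separable infinite dimensional Banach space on which every norm limit of finite rank operators is nuclear.
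\end{thmp}

\begin{proposition}\label{sharp}
Let $X$ be as in Theorem~{\rm P}, and let $K\in\NN$ be non-zero. Then $\|e^{nK}\|/\sqrt{\log n}\to\infty$.
\end{proposition}

\begin{proof}
If $K$ is nilpotent, then $e^{nK}$ is a non-constant polynomial in $n$, and the claim is clear. So assume that $K^k\neq0$ for all $k$.

Put $S=e^{nK}-I$. By the closed graph theorem, there is a constant $c$, depending only on $X$, such that $S=\sum_j\lambda_jy_j\otimes g_j$ with $\|y_j\|=\|g_j\|=1$, $\lambda_j\geq0$ and $\nu=\sum_j\lambda_j\leq c\|S\|$. Define $\alpha:X\to\ell_2$ and $\beta:\ell_2\to X$ by
$$
\alpha x=\bigl(\sqrt{\lambda_j}\,g_j(x)\bigr)_j,\qquad\beta\xi=\sum_j\sqrt{\lambda_j}\,\xi_jy_j.
$$
Both have norm at most $\sqrt\nu$, and $S=\beta\alpha$. The operator $R=\alpha\beta$ is quasinilpotent, because $R^{j+1}=\alpha S^j\beta$. Its matrix entries are $\sqrt{\lambda_i\lambda_j}\,g_i(y_j)$, so its Hilbert--Schmidt norm is at most $\nu$. Carleman's inequality \cite[XI.6.27]{ds} gives
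$$
\|(I-zR)^{-1}\|\leq\exp\bigl((1+|z|^2\nu^2)/2\bigr),\qquad z\in\C.
$$
The Cauchy estimates on $|z|=2$ yield $\|R^j\|\leq2^{1-j}e^{2\nu^2}$. Since $S^j=\beta R^{j-1}\alpha$ and $\nu\leq e^{\nu^2}$, we obtain $\|S^j\|\leq2^{2-j}e^{3\nu^2}$ for $j\geq1$.

Write $(\log(1+z))^k=\sum_{j\geq k}\gamma_jz^j$. Then $\sum_j|\gamma_j|2^{-j}=(\log2)^k\leq1$. Therefore
$$
n^k\|K^k\|=\|(\log(I+S))^k\|\leq4e^{3\nu^2}\leq4\exp\bigl(3c^2\|e^{nK}-I\|^2\bigr).
$$
Thus the lower limit of $\|e^{nK}-I\|^2/\log n$ is at least $k/(3c^2)$. Since $k$ is arbitrary, the claim follows.
\end{proof}

On Pisier's space, therefore, (B1) fails for every non-zero $K\in\NN$, and so does (A2) whenever $a_n=O(\sqrt{\log n})$. Consequently, among positive sequences with $a_n=o(n)$, the second condition in (\ref{an}) is necessary and sufficient for Theorem~\ref{all} to hold on all separable infinite dimensional Banach spaces.

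The operators of Theorem~\ref{loc} are necessarily different from those in \cite{shk}. The Kitai Criterion requires a dense set of vectors whose orbits tend to zero, and this is incompatible with (B2).

\begin{proposition}\label{kitai}
Suppose that $T\in L(X)$ has a dense set of vectors with bounded orbits. Then the non-hypercyclic vectors of $T$ cannot be covered by countably many proper closed subspaces.
\end{proposition}

\begin{proof}
Choose vectors $x_k$ with dense span such that $\sup_{n\geq0}\|T^nx_k\|\leq1$. The operator $J:\ell_1\to X$, $J\xi=\sum_k\xi_kx_k$, has dense range, and each vector in its range has a bounded orbit. If closed subspaces $Y_j$ cover the non-hypercyclic vectors, then the closed subspaces $J^{-1}(Y_j)$ cover $\ell_1$. By the Baire theorem one of them equals $\ell_1$, and the corresponding $Y_j$ equals $X$.
\end{proof}

We leave one question open. Proposition~\ref{sharp} rules out (B1) on Pisier's space, but it does not rule out (B2), since different vectors could approach their targets at different times. Does every separable infinite dimensional Banach space carry an operator satisfying (A1) and (B2)? By Corollary~\ref{ap}, a counterexample would have to fail the approximation property.

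\end{document}
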